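\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\dv}{div}

\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{ex}{Example}

\title{Unique continuation for parabolic operators:\\ the sharp regularity in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the regularity in time that a parabolic operator, with coefficients Lipschitz in space, needs for unique continuation in the space variables. The property holds for the modulus $s^{1/3}|\log s|$. It fails for $s^{1/3}|\log s|^{\beta}$, for every $\beta>1$, even with coefficients that are $C^\infty$ in space. More generally, an Osgood condition separates the two cases. This weakens the H\"older condition of Koch and Tataru [Comm. Partial Differential Equations {\bf 34} (2009), 305--366] and shows that their exponent $1/3$ is optimal.
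\end{abstract}

\section{Introduction}

A solution of the heat equation is analytic in the space variables, so its zeros spread from an open set along each time slice. Extending this fact to non-analytic coefficients is a classical problem, which goes back to Mizohata \cite{Miz}. Our subject is the least regularity under which the extension is possible.

We consider the operator
\begin{equation}\label{P}
Pu=\partial_tu-\sum_{k,l=1}^n a_{kl}(t,x)\,\partial_{x_k}\partial_{x_l}u
\end{equation}
on $I\times\Omega$, where $I$ is an open interval and $\Omega\subseteq\R^n$ is open and connected. The matrix $A=(a_{kl})$ is real and symmetric, and for some $a_0\in(0,1]$
\begin{equation}\label{ell}
a_0|\xi|^2\le A(t,x)\xi\cdot\xi\le a_0^{-1}|\xi|^2 .
\end{equation}
Let $\cH$ be the space of functions $u$ with $u,\partial_tu,\nabla u,\nabla^2u\in L^2$, where $\nabla=\nabla_x$. We say that $P$ has the \emph{unique continuation property} if every $u\in\cH_{\rm loc}(I\times\Omega)$ which satisfies
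\begin{equation}\label{ineq}
|Pu|\le C(|u|+|\nabla u|)
\end{equation}
and vanishes near a point $(t_0,x_0)$ also vanishes near $\{t_0\}\times\Omega$.

The role of the regularity in $x$ can be read from the elliptic case. For $n\ge3$ the examples of Pli\'s \cite{Plis} and Miller \cite{Miller} exclude H\"older coefficients, and those of Mandache \cite{Man} exclude the moduli of continuity that violate the Osgood condition. Jeznach \cite{Jez} recently proved elliptic unique continuation for a class of Osgood moduli. We shall assume that $A$ is Lipschitz in $x$.

The role of the regularity in $t$ is less clear. Saut and Scheurer \cite{SS} treated $C^1$ coefficients. Escauriaza and Fern\'andez \cite{EF} and Fern\'andez \cite{Fer} obtained strong forms of the property, for coefficients down to the H\"older class $C^{1/2}$ in $t$.

Koch and Tataru \cite{KT} use a scale invariant modulus in $t$ which, for small increments, is H\"older of order $1/3$. This is the weakest hypothesis we know of. To our knowledge it has been open whether $1/3$ is optimal, and even whether any regularity in $t$ is needed when $A$ is Lipschitz in $x$. The known examples with coefficients smooth in $x$ and rough in $t$ \cite{Miller,Man} concern a different property, backward uniqueness.

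Here we answer both questions. Let $\nu$ be the modulus of continuity of $A$ in $t$. Under mild conditions on the shape of $\nu$, we prove that unique continuation holds for the whole class if and only if
\[
\mu(s)=\sqrt{\frac{s\,\nu(s)^3}{|\log s|}}
\]
satisfies the Osgood condition. The counterexamples exist in every dimension $n\ge2$. For $n\ge3$ they have no lower order terms.

The positive half follows the scheme by which Del Santo, J\"ah and Paicu \cite{DJP} proved backward uniqueness for non-Lipschitz coefficients; see also Tarama \cite{Tar} and Del Santo and Prizzi \cite{DP}. The Carleman weight is generated by an Osgood modulus. The operator is cut into blocks, and on each block the coefficients are simplified in $x$ and mollified in $t$ at a scale fixed by the frequency. The convexity of the weight pays for the mollification, and the remainders are measured in a norm other than that of $L^2$.

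To reach the threshold we add one step: the mollification error is removed by a Fourier multiplier, whose size is a small power of the frequency. A loss of this kind is familiar from hyperbolic equations with log-Lipschitz coefficients \cite{CDS,CL}. The negative half superposes Gaussian solutions, in the tradition of the geometrical optics counterexamples of H\"ormander \cite{Hnu} and Alinhac \cite{Al}. An absorbing potential then turns the approximate solution into an exact real one.

Section \ref{sec:res} states the results. Section \ref{sec:tools} contains the estimates on a single block, and Section \ref{sec:carl} the Carleman estimate and the proof of uniqueness. The counterexample is built in Section \ref{sec:cex}.

\section{The uniqueness result and its converse}\label{sec:res}

\begin{defi}
Let $\eta\in C^1([1,+\infty))$ satisfy $\eta(r)\ge r$ and $0\le r\eta'(r)\le C_\eta\,\eta(r)$. For $0<s\le1/e$ set
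\[
\mu(s)=s\,\eta(|\log s|),\qquad \nu(s)=\big(s\,|\log s|\,\eta(|\log s|)^2\big)^{1/3},
\]
and $\nu(0)=0$. We call $(\mu,\nu)$ an \emph{admissible pair}. The \emph{Osgood condition} is
\begin{equation}\label{osg}
\int_0^{1/e}\frac{ds}{\mu(s)}=\int_1^{+\infty}\frac{dr}{\eta(r)}=+\infty .
\end{equation}
\end{defi}

\begin{rem}\label{rem1}
For $\theta\ge1$ we have $\eta(r)\le\eta(\theta r)\le\theta^{C_\eta}\eta(r)$. In particular $\eta$ grows at most polynomially. Moreover $s\le C\nu(s)$, and $\nu(s)\le C\nu(s')$ for $s\le s'$.
\end{rem}

The hypothesis on the coefficients is
\begin{equation}\label{reg}
|A(t,x)-A(t',x')|\le C\big(|x-x'|+\nu(|t-t'|)\big)\qquad\text{for } |t-t'|\le 1/e .
\end{equation}

\begin{thm}\label{thm1}
Let $(\mu,\nu)$ be an admissible pair which satisfies \eqref{osg}. If \eqref{ell} and \eqref{reg} hold, then $P$ has the unique continuation property.
\end{thm}

\begin{thm}\label{thm2}
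Let $(\mu,\nu)$ be an admissible pair which does not satisfy \eqref{osg}. Then there exist $x_*>0$, a function $a:\R\to[-\frac12,\frac12]$ with $|a(t)-a(t')|\le C\nu(|t-t'|)$ for $|t-t'|\le1/e$, and real functions $u,V$ of $(t,x,y)\in\R\times(-\infty,x_*)\times\R$, such that:
\begin{itemize}
\item[(i)] $u,V,\partial_tu,\partial_tV$ and all their derivatives in $(x,y)$ are continuous and bounded, and $|V|\le\frac12$;
\item[(ii)] $\partial_tu-\partial_x^2u-2a(t)\partial_x\partial_yu-\partial_y^2u+Vu=0$;
\item[(iii)] $u=V=0$ for $x\le0$, while $u(t,x,\cdot)\not\equiv0$ for all $t\in\R$ and $0<x<x_*$.
\end{itemize}
For every $n\ge3$ there is also a matrix $A$, satisfying \eqref{ell} and \eqref{reg} and $C^\infty$ in space, for which unique continuation fails for the equation $\partial_tU=\dv(A\nabla U)$.
\end{thm}

\begin{rem}
Since $A$ is Lipschitz in $x$, local weak solutions of $\partial_tu=\dv(A\nabla u)+b\cdot\nabla u+cu$, with $b,c$ bounded, belong to $\cH_{\rm loc}$ and satisfy \eqref{ineq}. So Theorem \ref{thm1} covers the divergence form as well.
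\end{rem}

\begin{rem}
We do not decide whether the potential can be avoided for $n=2$. We also make no claim about continuation from a zero of infinite order.
\end{rem}

\begin{ex}
The choice $\eta(r)=r^{(3\beta-1)/2}$, with $\beta\ge1$, gives $\nu(s)=s^{1/3}|\log s|^\beta$, and \eqref{osg} holds only for $\beta=1$. Hence for $n\ge2$ the modulus $s^{1/3}|\log s|^\beta$, $\beta\in\R$, guarantees unique continuation exactly when $\beta\le1$. In particular there is a counterexample whose coefficients are H\"older continuous in $t$ of every order less than $1/3$.
\end{ex}

\section{Regularization and estimates on a block}\label{sec:tools}

In this section $A$ satisfies \eqref{ell} and \eqref{reg} on $\R\times\R^n$. The symbol $\|\cdot\|$ is the norm of $L^2(\R^{1+n})$, and all functions that we estimate belong to $\cH$ and have compact support in $t$. We write $X\lesssim Y$ for $X\le CY$, where $C$ depends only on $n$, $\eta$ and the constants in \eqref{ell} and \eqref{reg}. Two further constants, $\kappa\le1$ and $\Lambda\ge1$, will be fixed in this order. The parameter $\tau$ is always large in terms of them.

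For a symmetric matrix $B=(b_{kl})$ and a function $\sigma$ of $x_n$ we set
\[
\cL(B,\sigma)=\partial_t-\sum_{k,l}b_{kl}\partial_{x_k}\partial_{x_l}-2\sigma\,Be_n\cdot\nabla-(\sigma^2+\sigma')b_{nn}.
\]
Thus $e^{\phi}Pe^{-\phi}=\cL(A,-\phi')$ when $\phi=\phi(x_n)$.

\subsection{Regularization in $t$}

A \emph{block} is a pair $(z,\tau)$ with $z\in\R^n$. To it we attach the ball $\cB$ with center $z$ and radius $\tau^{-1/2}$, the numbers
\[
r=\log\tau,\qquad \lambda=\Lambda\eta(r),\qquad \eps=\kappa\,\tau^{-3/2}\big(r/\eta(r)\big)^{1/2},
\]
and the norm
\[
\nn f=\sum_{|\alpha|\le2}\tau^{3/2-|\alpha|}\|\partial_x^\alpha f\| .
\]
Note that $\lambda\ge r$ and that $\lambda$ is smaller than any positive power of $\tau$. Since $|\log\eps|\le2r$, we have $\nu(\eps)^3\lesssim\eps r\eta(r)^2$. Therefore
\begin{equation}\label{scales}
\eps\le\tau^{-3/2},\qquad \tau^2\eps\nu(\eps)\lesssim\kappa^{4/3}r,\qquad
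\frac{\nu(\eps)}{\eps}\lesssim\kappa^{-2/3}\tau\eta(r),\qquad \lambda\nu(\eps)\le\tau^{-1/3}.
\end{equation}

Let $\rho\in C_0^\infty(-1,1)$ be even and nonnegative, with integral $1$. The function $g(s)=1_{s>0}-\int_{-\infty}^s\rho$ is odd, has bounded variation and is supported in $[-1,1]$. Define
\[
A^0(t)=A(t,z),\qquad A^\eps=\eps^{-1}\rho(\cdot/\eps)*A^0,\qquad H=g(\cdot/\eps)*A^0 .
\]
The matrix $A^\eps$ satisfies \eqref{ell}. As $g$ and $\rho'$ have mean zero,
\begin{equation}\label{moll}
H'=A^0-A^\eps,\qquad |H|\lesssim\eps\nu(\eps),\qquad |A^0-A^\eps|\lesssim\nu(\eps),\qquad|\partial_tA^\eps|\lesssim\nu(\eps)/\eps .
\end{equation}

\subsection{A Fourier multiplier}

Put $\zeta=\xi-i\tau e_n$. If $B$ depends only on $t$, the Fourier transform in $x$ turns $\cL(B,\tau)$ into $\partial_t+B\zeta\cdot\zeta$. Fix $\psi\in C_0^\infty(\R^n)$ with $0\le\psi\le1$ and $\psi=1$ on the ball of radius $2/a_0$. Then $\real A^\eps\zeta\cdot\zeta\ge\frac{a_0}2|\xi|^2$ and $|\xi|\ge\tau$ wherever $\psi(\xi/\tau)\ne1$. We define
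\[
q(t,\xi)=\psi(\xi/\tau)\,H(t)\zeta\cdot\zeta,\qquad Q=e^{q(t,D_x)} .
\]
By \eqref{scales} and \eqref{moll} we can fix $\kappa$ so that $|q|\le r/10$. Hence
\begin{equation}\label{loss}
\|Q^{\pm1}\|_{L^2\to L^2}\le\tau^{1/10}.
\end{equation}

\begin{defi}
An operator $E=\sum_{|\alpha|\le2}\tau^{3/2-|\alpha|}b_\alpha(t,x)\partial_x^\alpha$ is \emph{tame} for the block if $|b_\alpha|\lesssim1$ and $|\nabla b_\alpha|\lesssim\tau^{1/2}$.
\end{defi}

\begin{lem}\label{lemQ}
The multiplier $Q$ has the following properties.
\begin{itemize}
\item[(i)] If $|\nabla b|\lesssim\tau^{1/2}$, then $\|QbQ^{-1}-b\|_{L^2\to L^2}\lesssim\tau^{-1/5}$. Consequently, for tame $E$,
\[
\|(QEQ^{-1}-E)W\|\lesssim\tau^{-1/5}\nn W,\qquad \|QEQ^{-1}W\|\lesssim\nn W .
\]
\item[(ii)] $Q\cL(A^0,\tau)=(\cL(A^\eps,\tau)+R)Q$, where $\|RW\|\lesssim\nu(\eps)\|\cL(A^\eps,\tau)W\|$.
\item[(iii)] Let $\tilde Q$ belong to a block $(\tilde z,\tilde\tau)$ with $|\tilde z-z|\lesssim\tau^{-1/2}$ and $|\tilde\tau/\tau-1|\lesssim\lambda\tau^{-1/2}$. Then $\|Q\tilde Q^{-1}\|_{L^2\to L^2}\lesssim1$.
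\end{itemize}
\end{lem}

\begin{proof}
(i) The symbol $e^q-1$ is supported in $|\xi|\lesssim\tau$, and its derivatives of order $\alpha$ are $O(\tau^{1/10}(r/\tau)^{|\alpha|})$. Its convolution kernel $\mathcal K$ thus satisfies
\[
\int|x|\,|\mathcal K(t,x)|\,dx\lesssim\tau^{-9/10}r^{n+2}\lesssim\tau^{-4/5}.
\]
The kernel of $[Q,b]$ is $\mathcal K(t,x-x')(b(t,x')-b(t,x))$, so its norm is $O(\tau^{1/2-4/5})$. We conclude with \eqref{loss}, since $Q$ commutes with $\partial_x^\alpha$.

(ii) By \eqref{moll} the identity holds with the multiplier $R=(1-\psi(\xi/\tau))(A^0-A^\eps)\zeta\cdot\zeta$. Pair $(\partial_t+A^\eps\zeta\cdot\zeta)\hat W$ with $(1-\psi(\xi/\tau))^2|\xi|^2\hat W$ and take the real part. The term with $\partial_t$ integrates to zero, and we get
\[
\big\|(1-\psi(\xi/\tau))|\xi|^2\hat W\big\|\lesssim\|\cL(A^\eps,\tau)W\| .
\]
This gives the bound for $R$.

(iii) We have $|\tilde\eps-\eps|\lesssim\eps\lambda\tau^{-1/2}$. The function $g(\cdot/\eps)-g(\cdot/\tilde\eps)$ has mean zero and $L^1$ norm $O(|\tilde\eps-\eps|)$. So \eqref{reg} and \eqref{scales} give
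\[
\tau^2|H-\tilde H|\lesssim\tau^2\eps|\tilde z-z|+\tau^2|\tilde\eps-\eps|\nu(\eps)\lesssim1+r\lambda\tau^{-1/2}\lesssim1 .
\]
Replacing $\tau$ by $\tilde\tau$ in the other factors of $q$ changes it by $O(r\lambda\tau^{-1/2})$. Hence $|q-\tilde q|\lesssim1$.
\end{proof}

\subsection{An auxiliary estimate}

Let $\sigma(x_n)=\tau\big(1-\lambda(x_n-z_n)\big)$, which is comparable to $\tau$ on $3\cB$.

\begin{lem}\label{lemM}
If $\Lambda$ is large enough, then $\lambda^{1/2}\nn w\lesssim\|\cL(A^\eps,\sigma)w\|$ for all $w$ supported in $\R\times2\cB$.
\end{lem}

\begin{proof}
Write $B=A^\eps$ and $K=-\sigma'=\lambda\tau$. Then $\cL(B,\sigma)=S+T$, with
\[
S=-\sum b_{kl}\partial_{x_k}\partial_{x_l}-\sigma^2b_{nn},\qquad T=\partial_t-2\sigma Be_n\cdot\nabla+Kb_{nn}.
\]
The matrix $B$ depends only on $t$, and $K$ is constant. Integration by parts gives
\[
2\real\langle Sw,Tw\rangle=4K\|Be_n\cdot\nabla w\|^2+4K\|\sigma b_{nn}w\|^2-\iint\big(B'\nabla w\cdot\nabla\bar w-\sigma^2b_{nn}'|w|^2\big).
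\]
By ellipticity $\|\nabla^2w\|\lesssim\|Sw\|+\tau^2\|w\|$, and therefore $\|\nabla w\|^2\lesssim\tau^{-2}\|Sw\|^2+\tau^2\|w\|^2$. By \eqref{scales} and \eqref{moll}, $|B'|\lesssim\kappa^{-2/3}\Lambda^{-1}K$. Since $K\le\tau^2$, the last integral is bounded by a multiple of
\[
\kappa^{-2/3}\Lambda^{-1}\big(\|Sw\|^2+K\tau^2\|w\|^2\big).
\]
For large $\Lambda$ we obtain $\|Sw\|^2+\lambda\tau^3\|w\|^2\lesssim\|(S+T)w\|^2$. The lemma follows, because $\nn w^2\lesssim\tau^{-1}\|Sw\|^2+\tau^3\|w\|^2$ and $\lambda\le\tau$.
\end{proof}

From now on $\Lambda$ is fixed as in Lemma \ref{lemM}.

\section{The Carleman estimate}\label{sec:carl}

\subsection{The weight function}

The weight is that of \cite{Tar,DP,DJP}, applied to a space variable and to the modulus $\mu$. Under \eqref{osg} the function
\[
F(\theta)=\int_{1/\theta}^{1/e}\frac{ds}{\mu(s)}
\]
is an increasing bijection from $[e,+\infty)$ onto $[0,+\infty)$. For $\gamma>2\Lambda$ and $|x_n|\le2$ we set
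\[
\tau(x_n)=F^{-1}(\gamma-\Lambda x_n),\qquad \phi(x_n)=\int_{x_n}^{2}\tau(s)\,ds .
\]
Both functions are decreasing, and $\min\tau\to+\infty$ as $\gamma\to+\infty$. Moreover
\begin{equation}\label{ode}
\phi''=-\tau'=\Lambda\tau^2\mu(1/\tau)=\Lambda\tau\,\eta(\log\tau),\qquad |\tau''|\lesssim\Lambda^2\tau\,\eta(\log\tau)^2 .
\end{equation}

\subsection{The estimate and the proof of Theorem \ref{thm1}}

\begin{prop}\label{carl}
Assume \eqref{osg}, and let \eqref{ell} and \eqref{reg} hold on $\R\times\R^n$. There exist $\gamma_0,C>0$ such that, for $\gamma\ge\gamma_0$ and every $U\in\cH$ with compact support in $\{|x_n|<1\}$,
\begin{equation}\label{eq:carl}
\|\tau^{7/5}e^\phi U\|+\|\tau^{2/5}e^\phi\nabla U\|\le C\|\tau^{1/10}e^\phi PU\| .
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that the open set $O=\{x\in\Omega:(t_0,x)\notin\supp u\}$ is neither empty nor all of $\Omega$. Then there are $x^0\in O$ and a ball $B(x^0,R)\Subset\Omega$ which meets $\Omega\setminus O$. Choose $\theta>0$ so small that the segment $[t_0-\theta R,t_0+\theta R]\times\{x^0\}$ lies in $(I\times\Omega)\setminus\supp u$. The function $|x-x^0|^2+\theta^{-2}(t-t_0)^2$ attains its minimum on $\supp u$, and this minimum is less than $R^2$. At a minimum point we have $x\ne x^0$.

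We move this point to the origin and rotate the space variables. Then, locally, $\supp u\subseteq\{x_n\ge f(t,x')\}$, where $x=(x',x_n)$ and $f$ is smooth with $f(0)=0$. Take $x_n-f(t,x')+|x'|^2+t^2$ as the new last variable. By Remark \ref{rem1} this preserves \eqref{ell}, \eqref{ineq} and \eqref{reg} near the origin, and now
\[
0\in\supp u\subseteq\{x_n\ge|x'|^2+t^2\}.
\]
We extend $A$ from a small closed cube to $\R\times\R^n$ by composing it with the projection onto the cube.

Let $\delta>0$ be small, and let $\chi(x_n)$ be smooth, equal to $1$ for $x_n\le\delta$ and to $0$ for $x_n\ge2\delta$. Then $U=\chi u$ has compact support and
\[
|PU|\le C(|U|+|\nabla U|)+C\,1_{\{\delta\le x_n\le2\delta\}}(|u|+|\nabla u|).
\]
For large $\gamma$ the first term is absorbed by the left side of \eqref{eq:carl}. As $\tau$ and $\phi$ decrease, we find
\[
\|u\|_{L^2(\{x_n<\delta/2\})}\le Ce^{\phi(\delta)-\phi(\delta/2)}\le Ce^{-\delta\tau(\delta)/2}.
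\]
Letting $\gamma\to+\infty$ shows that $u=0$ near the origin, a contradiction.
\end{proof}

The rest of the section proves Proposition \ref{carl}. We put $v=e^\phi U$ and $P_\phi=e^\phi Pe^{-\phi}=\cL(A,\tau)$.

\subsection{Estimates for the localized operator}

By \eqref{ode}, the function $\tau$ changes by a factor $1+O(\Lambda\eta(\log\tau)\tau^{-1/2})$ over distances $O(\tau^{-1/2})$. So the radius $\tau^{-1/2}$ is slowly varying. By \cite[Section 1.4]{Hor} there are blocks $(z_j,\tau_j)$, with $\tau_j$ the value of $\tau$ at $z_j$, and functions $\chi_j\in C_0^\infty(\cB_j)$ with the following properties:
\[
\sum_j\chi_j=1\ \text{ for }|x_n|\le1,\qquad |\partial^\alpha\chi_j|\le C_\alpha\tau_j^{|\alpha|/2},
\]
and each ball $\cB_j$ meets a bounded number of balls $\cB_i$. When $\cB_i$ meets $\cB_j$ we write $i\sim j$. In this case Lemma \ref{lemQ}(iii) applies.

\begin{lem}\label{lemL}
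If $f$ is supported in $\R\times\cB_j$, then $\lambda_j^{1/2}\nn{Q_jf}_j\lesssim\|Q_jP_\phi f\|$.
\end{lem}

\begin{proof}
We drop the index $j$ everywhere except in $\tau_j$. Take cutoffs $\theta\in C_0^\infty(2\cB)$ and $\tilde\theta\in C_0^\infty(3\cB)$, equal to $1$ on $\cB$ and on $2\cB$ respectively, with derivatives of order $\alpha$ of size $O(\tau_j^{|\alpha|/2})$. Set
\[
G=\tilde\theta\,\big(\cL(A^\eps,\sigma)-\cL(A^\eps,\tau_j)\big).
\]
This operator has order one, and $\lambda^{-1}G$ is tame because $|\sigma-\tau_j|\lesssim\lambda\tau_j^{1/2}$ on $3\cB$. We have
\begin{equation}\label{dec}
P_\phi f=\big(\cL(A^0,\tau_j)+G+E_1+E_2+E_3\big)f,
\end{equation}
where
\begin{gather*}
E_1=\tilde\theta\big(\cL(A,\tau)-\cL(A^0,\tau)\big),\qquad E_2=\tilde\theta\big(\cL(A^0,\tau)-\cL(A^0,\sigma)\big),\\
E_3=\tilde\theta\big(\cL(A^0,\sigma)-\cL(A^0,\tau_j)\big)-G .
\end{gather*}
These three operators are tame. For $E_1$ we use $|A-A^0|\lesssim\tau_j^{-1/2}$ and $|\nabla A|\lesssim1$ on $3\cB$. For $E_2$ we use \eqref{ode}: the function $\sigma$ is the first order Taylor polynomial of $\tau$ at $z$, so
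\[
|\tau-\sigma|\lesssim\lambda^2,\qquad|\tau'-\sigma'|\lesssim\lambda^2\tau_j^{1/2},\qquad|\tau''|\lesssim\lambda^2\tau_j .
\]
For $E_3$ we use $\lambda|A^0-A^\eps|\lesssim1$.

Let $W=Qf$ and $Y=(\cL(A^\eps,\tau_j)+G)W$. Applying $Q$ to \eqref{dec} and using Lemma \ref{lemQ}(i) and (ii), we obtain
\[
\|Y\|\lesssim\|QP_\phi f\|+(1+\lambda\tau_j^{-1/5})\nn W+\nu(\eps)\big(\|Y\|+\lambda\nn W\big).
\]
In view of \eqref{scales} this gives
\begin{equation}\label{Y}
\|Y\|\lesssim\|QP_\phi f\|+\nn W .
\end{equation}
Next, $\cL(A^\eps,\sigma)(\theta W)=\theta Y+[\cL(A^\eps,\tau_j)+G,\theta]W$, and the commutator is tame. Lemma \ref{lemM} yields
\begin{equation}\label{thW}
\lambda^{1/2}\nn{\theta W}\lesssim\|Y\|+\nn W .
\end{equation}
Finally, $\theta\partial^\alpha f=\partial^\alpha f$ implies $(1-\theta)\partial^\alpha W=(Q\theta Q^{-1}-\theta)\partial^\alpha W$. In the norm $\nn\cdot$, a derivative falling on $\theta$ gains a factor $\tau_j^{-1/2}$. Hence $\nn{(1-\theta)W}\lesssim\tau_j^{-1/5}\nn W$ by Lemma \ref{lemQ}(i), and so $\nn W\lesssim\nn{\theta W}$. We insert this and \eqref{Y} in \eqref{thW}. Since $\lambda\ge\log\tau_j$ is large, the term $\nn W$ on the right is absorbed.
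\end{proof}

\subsection{End of the proof}

Let $W_j=Q_j(\chi_jv)$. Only finitely many $W_j$ are nonzero. The operator $[P_\phi,\chi_j]$ is tame for the block $j$. Its coefficients are supported in $\cB_j$, where $v=\sum_{i\sim j}\chi_iv$. By Lemma \ref{lemQ}(i) and (iii),
\[
\|Q_j[P_\phi,\chi_j]v\|\lesssim\sum_{i\sim j}\nn{Q_j\chi_iv}_j\lesssim\sum_{i\sim j}\nn{W_i}_i .
\]
Lemma \ref{lemL} and \eqref{loss} now give
\[
\lambda_j\nn{W_j}_j^2\lesssim\tau_j^{1/5}\|\chi_jP_\phi v\|^2+\sum_{i\sim j}\nn{W_i}_i^2 .
\]
We sum over $j$. Since $\min\lambda_j\to+\infty$ as $\gamma\to+\infty$, the last term is absorbed. Using \eqref{loss} once more,
\[
\sum_j\tau_j^{-1/5}\nn{\chi_jv}_j^2\le\sum_j\nn{W_j}_j^2\lesssim\|\tau^{1/10}P_\phi v\|^2 .
\]
The left side controls $\|\tau^{7/5}v\|^2+\|\tau^{2/5}\nabla v\|^2$. As $e^\phi\nabla U=\nabla v+\tau ve_n$, this proves \eqref{eq:carl}. \qed

\section{The counterexample}\label{sec:cex}

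We now prove Theorem \ref{thm2}, so we assume $\int_1^\infty dr/\eta(r)<+\infty$. The notation of Sections \ref{sec:tools} and \ref{sec:carl} is no longer in force. The space variables are $x\in\R$ and $y\in\T=\R/2\pi\Z$, and
\[
P=\partial_t-\partial_x^2-2a(t)\partial_x\partial_y-\partial_y^2 .
\]
We work in $0<x\le x_1$, with $x_1$ small. The symbol $o(1)$ refers to $x\to0$ and is uniform in all other variables. Implicit constants do not depend on $x_1$.

\subsection{The coefficient and the scales}

For a large integer $N$ let $\eps_m=N^{-m}$ and $\alpha_m=\nu(\eps_m)$. By Remark \ref{rem1}, with $C$ independent of $N$,
\begin{equation}\label{ratio}
N^{-i/3}\le\alpha_{m+i}/\alpha_m\le(1+i)^CN^{-i/3}\qquad(m\ge1,\ i\ge0).
\end{equation}
We can therefore fix $N$ so that, for all $m$,
\begin{equation}\label{lac}
5\sum_{1\le m'<m}\frac{\alpha_{m'}\eps_m^2}{\eps_{m'}}+2\sum_{m'>m}\alpha_{m'}\eps_{m'}\le\frac{\alpha_m\eps_m}{100}.
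\end{equation}
Choose $m_0\ge1$ with $\sum_{m\ge m_0}\alpha_m\le1/100$, and define
\[
a(t)=\sum_{m\ge m_0}\alpha_m\sin(t/\eps_m).
\]
If $\eps_{m+1}<|t-t'|\le\eps_m$, splitting the series at $m$ and using \eqref{ratio} gives $|a(t)-a(t')|\lesssim\alpha_m\lesssim\nu(|t-t'|)$. So $a$ has the required modulus of continuity.

Define $r=r(x)$ by $\int_r^\infty ds/\eta(s)=x^2$, and set
\[
\tau=e^r,\quad K=-\tau'=2x\,\eta(r)\tau,\quad L=\frac rx,\quad d=\Big(\frac{12N^{4/3}L}{K}\Big)^{1/2},\quad\Psi(x)=-\int_x^{x_1}\tau(s)\,ds .
\]
From $x^2\ge r/\eta(2r)$ we see that $1/x=\tau^{o(1)}$. It follows that
\[
K=\tau^{1+o(1)},\qquad L=\tau^{o(1)},\qquad d=\tau^{-1/2+o(1)},
\]
and that the logarithmic derivatives of $\tau,K,L,d$ are bounded by $\tau^{o(1)}$. In particular these four functions change by a factor $1+o(1)$ over distances $O(d)$. For every $c>0$, the quantity $e^{-cL}=\tau^{-c/x}$ tends to $0$ faster than any power of $\tau$.

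Let $m=m(x)$ be the largest index with $\tau^2\eps_m\alpha_m\ge L$. Write $\eps=\eps_m$, $\alpha=\alpha_m$ and $D=\tau^2\eps\alpha$. By \eqref{ratio},
\begin{equation}\label{D}
L\le D\le N^{4/3}L .
\end{equation}
Hence $\eps=\tau^{-3/2+o(1)}$, and $\alpha^3$ is comparable to $\eps r\eta(r)^2$. Cubing \eqref{D}, we find that $\eps^2$ is comparable to $rx^{-3/2}\tau^{-3}/\eta(r)$. Consequently
\begin{equation}\label{small}
K\tau^2\eps^2\lesssim x^{1/2}L,\qquad Kd\,\tau\eps\lesssim x^{1/4}L .
\end{equation}

\subsection{Gaussian solutions}

Put $x_{l+1}=x_l-d(x_l)$ for $l\ge1$. This sequence decreases to $0$. To each $p=(l,j)$, with $l\ge1$ and $j\in\Z$, we attach a solution of $Pu=0$. In its definition, and in Lemma \ref{lemG}, the quantities $\tau,K,L,d,m,\eps,\alpha,D$ are evaluated at $x_l$. Let
\[
t_p=j\pi\eps,\qquad s=t-t_p,\qquad z=x-x_l,\qquad h(s)=\int_{t_p}^{t_p+s}a(t')\,dt',\qquad b=\sum_{m_0\le m'<m}\alpha_{m'}\sin(t_p/\eps_{m'}).
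\]
Choose an integer $k=k_p$ with $|k-\tau/2|\le4$, depending only on $l$ and on the parity of $j$, whose class modulo $4$ determines the parities of $l$ and $j$. Let $\beta$ be the root of
\[
\beta^2+2kb\beta+k^2=\tau^2
\]
which has the sign of $(-1)^j$. Since $|b|\le1/100$, the number $c_p=2k|\beta|/\tau^2$ lies in $[\frac45,1]$. With $\zeta=\tau+i\beta$ and $Z=z+2ikh(s)$ we define, for $|s|\le\pi\eps$ and $|z|\le d$,
\[
f_p=(1+4Ks)^{-1/2}\exp\Big(\Psi(x_l)+\zeta Z+(\zeta^2-k^2)s-\frac{K(Z+2\zeta s)^2}{1+4Ks}\Big).
\]
Here $K|s|\le\tau^{-1/2+o(1)}$. As a function of $(s,Z)$, the product $e^{k^2s}f_p$ is a Galilean transform of a Gaussian, so it solves the heat equation. Since $h'=a$,
\[
\partial_tf_p=\partial_x^2f_p+2ika\,\partial_xf_p-k^2f_p,\qquad\text{that is,}\qquad P(f_pe^{iky})=0 .
\]

\begin{lem}\label{lemG}
For $|s|\le\pi\eps$ and $|z|\le d$,
\[
\Big|\log|f_p|-\Psi(x)+\tfrac12Kz^2+c_pD\big(1-\cos(s/\eps)\big)\Big|\le\frac D{50}.
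\]
\end{lem}

\begin{proof}
By the choice of $\beta$,
\[
\real\big(\zeta Z+(\zeta^2-k^2)s\big)=\tau z-2k\beta\big(h(s)-bs\big).
\]
The term of index $m$ in the series for $a$ contributes $(-1)^j\alpha\eps(1-\cos(s/\eps))$ to $h(s)-bs$. A term with $m'<m$ contributes at most $\alpha_{m'}s^2/(2\eps_{m'})$ in absolute value, and a term with $m'>m$ at most $2\alpha_{m'}\eps_{m'}$. By \eqref{lac}, the real part above equals $\tau z-c_pD(1-\cos(s/\eps))$ up to an error of at most $D/100$.

Next, $Z+2\zeta s=z+O(\tau\eps)$. By \eqref{small}, the last term in the exponent is $-Kz^2+o(1)L$. The factor in front is $1+o(1)$. Finally, Taylor's formula gives $\Psi(x)=\Psi(x_l)+\tau z-\frac12Kz^2+o(1)$. We conclude with \eqref{D}.
\end{proof}

\subsection{An approximate solution}

Fix $\chi\in C_0^\infty(-\frac56,\frac56)$, with $0\le\chi\le1$ and $\chi=1$ on $[-\frac23,\frac23]$. Let $\chi_p=\chi(z/d)\,\chi(s/(\pi\eps))$, and for $0<x\le x_1$ put
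\[
u_0=\real\sum_p\chi_pf_pe^{ik_py},\qquad M(t,x)=\Big(\sum_p|\chi_pf_p|^2\Big)^{1/2}.
\]
At each $(t,x)$ at least one $\chi_p$ equals $1$, so $M>0$. Only two consecutive values of $l$ can contribute, and for each of them only two consecutive values of $j$. Thus there are at most four terms, and their frequencies $k_p$ are distinct. Both $u_0$ and $M$ are $2\pi$-periodic in $t$.

\begin{lem}\label{lemD}
Let $(t,x)\in\supp\chi_p$ and $x\le x_1$. If $|z|\ge\frac23d$ or $|s|\ge\frac23\pi\eps$, then $|f_p|\le e^{-L/2}M$, where $L=L(x_l)$.
\end{lem}

\begin{proof}
It suffices to find $p'$ with $\chi_{p'}(t,x)=1$ and $\log|f_{p'}|-\log|f_p|\ge L/2$. We mark with a prime the quantities attached to $p'$.

Suppose that $|z|\ge\frac23d$. Choose $l'=l\pm1$ with $|z'|\le(\frac13+o(1))d$, and then $j'$ with $|s'|\le\pi\eps'/2$. By Lemma \ref{lemG},
\[
\log|f_{p'}|-\log|f_p|\ge\big(\tfrac16-o(1)\big)Kd^2-\tfrac{51}{50}D'-\tfrac1{50}D .
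\]
This exceeds $L/2$, by \eqref{D} and because $Kd^2=12N^{4/3}L$.

Suppose that $|z|<\frac23d$ and $|s|\ge\frac23\pi\eps$. Choose $l'=l$ and $j'=j\pm1$ with $|s'|\le\pi\eps/3$. Then the difference is at least $(\frac45\cdot\frac32-\frac12-\frac1{25})D\ge L/2$.
\end{proof}

From now on $\tau$ and $L$ are again functions of $x$. We write $g=\cO(g_0)$ if every derivative of $g$ in $(x,y)$, of order $i\ge0$, is continuous and bounded by $C_i\tau^{C_i}g_0$.

The formula for $f_p$ shows that $f_p$ and $\partial_tf_p$ are $\cO(|f_p|)$, with $|\partial_xf_p|\lesssim\tau|f_p|$ and $|\partial_tf_p|\lesssim\tau^2|f_p|$. By Lemma \ref{lemD}, $|f_p|\le M$ on $\supp\chi_p$. Hence
\begin{equation}\label{M}
u_0,\ \partial_tu_0,\ M,\ \partial_tM=\cO(M),\qquad|\partial_xM|\lesssim\tau M,\qquad|\partial_tM|\lesssim\tau^2M .
\end{equation}
Every term of $Pu_0$ contains a derivative of some $\chi_p$. So Lemma \ref{lemD} also gives
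\begin{equation}\label{err}
Pu_0=\cO(e^{-L/3}M).
\end{equation}
Finally $\log M\le\Psi+CL$, and $\Psi\le-\frac12\tau^{1/2}$ near $x=0$. Thus $M\to0$ faster than any power of $\tau$ as $x\to0$.

\subsection{Correction near the nodal set}

We cannot divide $Pu_0$ by $u_0$, which has zeros. We first move the error away from them.

We use Nazarov's form of the Tur\'an lemma \cite{Naz}. It states that there is an absolute constant $C_0$ such that, for distinct integers $n_1,\dots,n_J$ and every set $E\subseteq\T$ of positive measure,
\[
\sum_{i=1}^J|\gamma_i|\le\Big(\frac{C_0}{|E|}\Big)^{J-1}\sup_{y\in E}\Big|\sum_{i=1}^J\gamma_ie^{in_iy}\Big|\qquad(\gamma_i\in\mathbb C).
\]
The function $\tilde\tau(x)=\sum_l\tau(x_l)\chi((x-x_l)/d(x_l))$ is comparable to $\tau$ and is $\cO(\tau)$. Put $\delta=\tilde\tau^{-14}$. For fixed $(t,x)$, the polynomial $u_0(t,x,\cdot)$ has at most eight terms, and the moduli of its coefficients add up to at least $M$. Therefore
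\begin{equation}\label{thin}
E_{t,x}=\{y\in\T:|u_0|\le2\delta M\}\qquad\text{satisfies}\qquad|E_{t,x}|\lesssim\delta^{1/7}\lesssim\tau^{-2}.
\end{equation}
Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $(-2,2)$. Define
\[
\Theta=\tilde\tau^4\,\vartheta\Big(\frac{u_0}{\delta M}\Big).
\]
By \eqref{M}, $\Theta$ and $\partial_t\Theta$ are $\cO(1)$. Divide $\T$ into arcs whose length is comparable to $\tau^{-2}$ and at least $2|E_{t,x}|$. On at least half of each arc we have $\Theta=\tilde\tau^4$. The Poincar\'e inequality on each arc gives, for all real $W\in H^1(\T)$,
\begin{equation}\label{coer}
\tau^4\int_\T W^2\,dy\lesssim\int_\T\big((\partial_yW)^2+\Theta W^2\big)\,dy .
\end{equation}

\begin{lem}\label{lemW}
Let $M_*=e^{-L/4}M$. There is a real function $w$, $2\pi$-periodic in $t$ and $y$, such that $(P+\Theta)w=-Pu_0$ for $0<x<x_1$, and such that $w$ and $\partial_tw$ are $\cO(M_*)$ for $0<x\le x_1/2$.
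\end{lem}

\begin{proof}
We first solve the equation for $x'<x<x_1$, where $x'>0$, with zero Dirichlet data. There $\Theta$ is bounded and nonnegative, so the map taking $w(0)$ to $w(2\pi)$ is a strict contraction of $L^2$. Its fixed point gives a solution which is periodic in $t$.

Put $W=w/M_*$. We multiply the equation by $w/M_*^2$ and integrate over $(x',x_1)$ and over one period in $t$ and $y$. By \eqref{M}, $|\partial_x\log M_*|^2+|\partial_t\log M_*|\lesssim\tau^2$. Therefore
\[
\int\Big(\tfrac12|\nabla W|^2+\Theta W^2-C\tau^2W^2\Big)\le\int\frac{|Pu_0|}{M_*}\,|W| .
\]
The quotient $Pu_0/M_*$ is bounded, by \eqref{err}. If $x_1$ is small, \eqref{coer} absorbs the negative term, and $\|W\|_{L^2}$ is bounded independently of $x'$. A weak limit as $x'\to0$ gives a solution $w$ on $0<x<x_1$ with $w/M_*\in L^2$.

Consider a parabolic cylinder of radius $\tau^{-1}$ centered at a point with $x\le x_1/2$. On it $M_*$ varies by a bounded factor. Space derivatives commute with $P$, and $\Theta=\cO(1)$, $Pu_0=\cO(M_*)$. We differentiate the equation in $(x,y)$ and apply the interior energy estimate repeatedly. This bounds each space derivative of $w$ in $L^2$, on a smaller cylinder, by $M_*$ times a power of $\tau$. The equation gives the same bounds for the space derivatives of $\partial_tw$. Sobolev's embedding yields $w=\cO(M_*)$, and the equation then yields $\partial_tw=\cO(M_*)$.
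\end{proof}

\subsection{End of the proof of Theorem \ref{thm2}}

Let $u=u_0+w$, so that $Pu=-\Theta w$. Since $e^{-L/4}$ decays faster than any power of $\tau$, there is $x_*\in(0,x_1/2)$ such that $|w|\le\delta M/2$ for $0<x<x_*$. On the open set $\{|u_0|>\frac34\delta M\}$ we then have $|u|\ge\delta M/4$, and this set contains $\supp\Theta$. Define $V=\Theta w/u$ there, and $V=0$ elsewhere. Then
\[
Pu+Vu=0,\qquad V,\ \partial_tV=\cO(e^{-L/4}),\qquad u,\ \partial_tu=\cO(M).
\]
So $u,V,\partial_tu,\partial_tV$ and all their space derivatives tend to $0$ uniformly as $x\to0$. We extend $u$ and $V$ by zero to $x\le0$, and decrease $x_*$ so that $|V|\le\frac12$. This proves (i) and (ii). For $0<x<x_*$ we have $u\ne0$ outside $E_{t,x}$, and $E_{t,x}\ne\T$ by \eqref{thin}. This proves (iii).

Finally, add a third space variable $y'$. The function $U=e^{-t}u(t,x,y)\cos y'$ solves
\[
\partial_tU=\dv(A\nabla U),\qquad A=\begin{pmatrix}1&a(t)&0\\ a(t)&1&0\\0&0&1+V(t,x,y)\end{pmatrix}.
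\]
This matrix satisfies \eqref{ell} and \eqref{reg} and is $C^\infty$ in space. The solution $U$ vanishes for $x\le0$, and it does not vanish identically on any time slice. For $n>3$ we complete $A$ by an identity block and let $U$ be independent of the remaining variables. \qed

\end{document}
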